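\documentclass[12pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\vp}{\varphi}
\newcommand{\R}{\mathbb R}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\qed}{\hfill\rule{1ex}{1ex}\medskip}

\begin{document}

\title{The Mandelstam representation of the planar\\ four-point function to all orders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Mandelstam representation for all renormalized planar four-point graphs of massive field theories, at any loop order, under a sharp condition on the external masses which always holds for the lightest particle. We also show that the double spectral function vanishes below the Landau curves of the lowest order graphs. For massive $\vp^4_4$-theory we obtain the representation for the full amplitude, nonplanar graphs included, up to three loops. The proof rescales the $\al$-parameters by a harmonic function on the dual graph. This gives the exponent of every planar graph the form it has for the one-loop box.
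\end{abstract}

\section{Introduction}

In 1958 Mandelstam conjectured that the two-particle scattering amplitude is analytic in both energy and momentum transfer, apart from the poles and the real cuts required by unitarity [Man1]. The amplitude is then given by a double dispersion relation. He verified this in low orders of perturbation theory [Man2], and special families such as the ladder graphs were treated soon afterwards [Wan]. Proofs to all orders were put forward by Eden [Ed] and by Landshoff, Polkinghorne and Taylor [LPT]. They turned out to have a gap. The same authors found a planar two-loop graph which, for sufficiently heavy external particles, has complex singularities on the physical sheet, attached to isolated real points of the Landau curve [ELPT], [ELOP].

This left undecided the case of main interest, where the scattered particle is the lightest one of the theory. Under the name of maximal analyticity the conjecture is a standard assumption of the present S-matrix bootstrap. Correia, Sever and Zhiboedov point out that the gap has not been closed [CSZ1]. They list the conjecture as an important open problem even in perturbation theory [CSZ2], and they show that Landau curves accumulate at finite energy, which makes an analysis graph by graph look unpromising. The results known to all orders concern smaller domains: single dispersion relations for restricted momentum transfer [Nak], [Tod], the axiomatic domains [BEG], [Mar], and Mizera's crossing domains for planar graphs [Miz]. On the Coulomb branch of planar $\mathcal N=4$ Yang-Mills theory the representation has been checked at two loops, and maximal analyticity has been argued for at three [CH], [AAHZ].

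For massive $\vp^4_4$-theory Kopper [Kop] has shown that the renormalized four-point function is continuous for all real momenta, so that it has a value at each physical point. Here we ask of which analytic function these values are the boundary values, and we answer the question for the planar graphs. {\it If all lines have mass at least $m$, and the external masses are below $\sqrt2\,m$, then every renormalized one-particle irreducible planar graph is analytic in the product of the $s$- and $t$-planes cut from the normal thresholds, and it satisfies the Mandelstam representation.} The constant $\sqrt2$ is optimal. We also prove that the double spectral function vanishes below the expected boundary curves. In particular the conjecture holds to all orders for the leading colour-ordered amplitude of matrix $\vp^4_4$-theory at large $N$ [tH]. A variant of the method handles the first nonplanar graph of $\vp^4_4$-theory and gives the representation of the full amplitude up to three loops. General nonplanar graphs are not covered, and for them the conjecture remains open.

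For a planar graph, analyticity is elementary when $\im s$ and $\im t$ have the same sign. For opposite signs the contour of the $\al$-parameters has to be deformed by a finite amount. We do this explicitly, without solving the Landau equations. The deformation is Doob's $h$-transform [Doo] of the dual graph, viewed as an electrical network. It is the parametric form of the dual conformal transformations [DHSS], and for dual conformally invariant integrals it is related to the reduction to one-loop integrals in [PSV]. The new observations are that the transformation can be used for graphs having no such invariance, and that the effective masses it produces obey the inequalities needed for analyticity.

Section 2 recalls the parametric integrals, disposes of the ultraviolet divergences and states the theorems. In section 3 we establish the properties of the transformation. Analyticity is deduced in section 4, the support of the double spectral function in section 5, and the nonplanar graph is treated in section 6.

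\section{The parametric integrals}

Let $G$ be a one-particle irreducible (1PI) graph with set of internal lines $E$ and $L$ loops. It has four legs, several of which may be attached to the same vertex. They carry incoming momenta $p_i$, and
\[
p_i^2=M_i^2\ge0\,,\quad s=(p_1+p_2)^2,\quad t=(p_2+p_3)^2,\quad u=\sum M_i^2-s-t\,.
\]
The line $e$ has mass $m_e>0$, and its propagator is raised to the power $\nu_e$. Up to a factor independent of the momenta, the Feynman integral in dimension $D$ is [Nak], [Spe]
\begin{equation}
I(D,\nu;s,t)=\int_{\R_+^E}d\mu(\al)\,e^{-\Phi(\al)},\qquad
d\mu=U^{-D/2}\prod_e\al_e^{\nu_e}\,\frac{d\al_e}{\al_e}\,,
\label{I}
\end{equation}
\[
\Phi=S-Q\,,\qquad S=\sum_e m_e^2\,\al_e\,.
\]
Here $U$ and $Q$ are the determinant and the quadratic form in the $p_i$ produced by the Gaussian integration over the loop momenta. Both $U$ and $F=U\Phi$ are homogeneous polynomials in $\al$, of degrees $L$ and $L+1$, and $F$ is affine in $s,t$. Let $\ga\subset E$ be nonempty with $L_\ga$ loops. Every monomial of $U$ and $F$ has degree at least $L_\ga$ in the variables of $\ga$. We put
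\[
\om_\ga=\sum_{e\in\ga}\nu_e-\tfrac D2\,L_\ga\,,\qquad \om=\om_E\,,
\]
and call the complex parameters $(D,\nu)$ {\it convergent} if $\re\om_\ga>0$ for all $\ga$. In that case the power counting theorem [Spe] and homogeneity give
\begin{equation}
\int|d\mu|\ e^{-\eta S}=K\,\eta^{-\re\om}<\infty\qquad(\eta>0)\,,
\label{pc}
\end{equation}
with $K$ locally bounded in $(D,\nu)$. Divergent integrals are reduced to convergent ones by partial integration, following Panzer [Pan].

\medskip\noindent
{\bf Lemma}: {\it Suppose that $\Phi\ge\eta S$ for some $\eta>0$, all $\al$, and all $(s,t)$ in an open subset of $\R^2$. For these $(s,t)$ the integral $I$ extends meromorphically to all $(D,\nu)$. Near any given $(D,\nu)$ it is a finite sum
\begin{equation}
I(D,\nu;s,t)=\sum_j r_j(D,\nu;s,t)\ I(D+2k_j,\nu+n_j;s,t)
\label{red}
\end{equation}
of integrals with convergent parameters. The $r_j$ are polynomials in $D,s,t$ divided by products of factors $\om_\ga+k$, $k\in\mathbb N_0$.}

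\medskip\noindent
{\it Proof}: For convergent $(D,\nu)$ substitute $\al_e\to x\al_e$, $e\in\ga$, in (\ref{I}) and differentiate at $x=1$. With $\theta=\sum_{e\in\ga}\al_e\partial_{\al_e}-L_\ga$ this gives
\[
\om_\ga\,I=\int d\mu\ e^{-\Phi}\Big(\frac D2\,\frac{\theta U}{U}+\frac{U\,\theta F-F\,\theta U}{U^2}\Big)\,.
\]
Expand the numerators. A term $\al^n/U^k$ shifts $(D,\nu)$ to $(D+2k,\nu+n)$. By the degree bounds above no $\om_{\ga'}$ decreases under this shift. Since $\theta$ annihilates the monomials of degree $L_\ga$ in $\ga$, the value of $\om_\ga$ increases by at least one. After finitely many steps all shifted parameters are therefore convergent at the given point, and the resulting identity provides the continuation. \qed

In $\vp^4_4$-theory we take $m$ to be the physical mass and put the legs on shell. The renormalized amplitude of $G$ is the value at $D=4$ of a finite sum
\begin{equation}
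\sum_{G'}Z_{G'}(D)\,I_{G'}(D,1;s,t)\,,
\label{ren}
\end{equation}
where the $Z_{G'}$ are meromorphic and independent of $s,t$, and $I_{G'}=1$ if $G'$ has no line [BM]. The graphs $G'$ arise from $G$ by contracting lines.\footnote{A wave function counter term contracts one of the two adjacent lines. The renormalization conditions only affect the $Z_{G'}$.} The value at $D=4$ is the mean over a small circle around this point. In theories with spin or derivative couplings the numerators produce further shifts of $(D,\nu)$, with coefficients polynomial in the external momenta [Tar], so what follows applies to their scalar form factors as well.

Let $s_0,t_0>0$, and let $d_s$, $d_t$ be the distances of $s$ from $[s_0,\infty)$ and of $t$ from $[t_0,\infty)$. We say that $f(s,t)$ is {\it of Mandelstam type with thresholds $s_0,t_0$} if it is holomorphic for $d_s,d_t>0$ and if, for some $K$ and $k$,
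\begin{equation}
|f(s,t)|\le K\,(1+|s|+|t|)^k\,(1+d_s^{-1}+d_t^{-1})^k\,.
\label{temp}
\end{equation}
By (\ref{temp}) the four boundary values $f_{\pm\pm}$ on $\R^2$ are tempered distributions [Vla]. The {\it double spectral function} is $\rho=-\frac14(f_{++}-f_{+-}-f_{-+}+f_{--})$. Subtracting Taylor polynomials at the origin and applying Cauchy's formula in each variable, one obtains for large $n$ the Mandelstam representation
\begin{equation}
f(s,t)=\frac{s^nt^n}{\pi^2}\iint\frac{\rho(s',t')\,ds'dt'}{s'^n\,t'^n\,(s'-s)(t'-t)}+\sum_{j<n}\big(s^jf_j(t)+t^jg_j(s)\big)\,,
\label{man}
\end{equation}
in which the $f_j$, $g_j$ satisfy single dispersion relations.

We call $G$ {\it planar} if it can be drawn in a disc without crossings, the legs ending on the boundary in the order $1,2,3,4$. An {\it $s$-cut} is a set of lines whose removal separates the legs $1,2$ from $3,4$. A {\it $t$-cut} separates $2,3$ from $4,1$, and an {\it $i$-cut} separates the leg $i$ from the other three. We assume that for some $s_0,t_0>0$ and $0<\kappa<1$
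\begin{equation}
\begin{aligned}
&\Big(\sum_{e\in\mathcal C}m_e\Big)^2\ge s_0\ \text{ for all $s$-cuts }\mathcal C\,,\qquad
\Big(\sum_{e\in\mathcal C}m_e\Big)^2\ge t_0\ \text{ for all $t$-cuts }\mathcal C\,,\\
&M_i^2\le(1-\kappa)\sum_{e\in\mathcal C}m_e^2\ \text{ for all $i$-cuts }\mathcal C\,,\quad i=1,\dots,4\,.
\end{aligned}
\label{H}
\end{equation}
Thus $s_0$ and $t_0$ may be taken to be the lowest normal thresholds. In a 1PI graph every cut has at least two lines. If $m_e\ge m$ and $M_i^2<2m^2$, then (\ref{H}) holds with $s_0=t_0=4m^2$.

\medskip\noindent
{\bf Theorem 1}: {\it Let $G$ be planar and 1PI, and assume (\ref{H}). Then $I(D,\nu;s,t)$ is of Mandelstam type with thresholds $s_0,t_0$, locally uniformly in $(D,\nu)$ outside the poles. The renormalized amplitude of $G$ is of Mandelstam type with the same thresholds.}

\medskip\noindent
{\bf Theorem 2}: {\it In Theorem 1 let all $M_i=M$, and write $s_0=4r^2$, $t_0=4r'^2$ with $r,r'>0$. Assume further that $\sum_{e\in\mathcal C}m_e\ge r+r'$ for all $i$-cuts, and that $\zeta=r^2+r'^2-M^2>0$. Then the double spectral function is supported in
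\[
s>s_0\,,\quad t>t_0\,,\quad (s-s_0)(t-t_0)\ge4\zeta^2\,.
\]}

\noindent
{\bf Theorem 3}: {\it Up to three loops, the renormalized on-shell four-point function of one-component massive $\vp^4_4$-theory is a sum $f_1(s,t)+f_2(t,u)+f_3(u,s)$ of functions of Mandelstam type with thresholds $4m^2$.}

\medskip
Contracting lines preserves planarity and irreducibility, and a cut of the contracted graph is a cut of $G$. So the graphs $G'$ in (\ref{ren}) inherit the hypotheses of Theorems 1 and 2. The conclusions are preserved under multiplication by polynomials, finite sums and averages over $D$. In view of (\ref{red}) and (\ref{ren}) {\it it suffices to treat convergent $(D,\nu)$}, which we assume from now on. The hypothesis of the Lemma will be verified along the way.

\section{Harmonic rescaling of the $\al$-parameters}

Let $G$ be planar. Its lines and legs divide the disc into $L$ inner faces and four outer ones. We give the number $i$ to the outer face between the legs $i-1$ and $i$, counting modulo 4. Every line separates two different faces $v,w$, and we write $e=vw$. We regard the faces as the nodes of a network in which $e$ has conductance $\al_e$. For a function $y$ on the faces we set
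\[
\mathcal E_\al(y)=\sum_{e=vw}\al_e\,(y(v)-y(w))^2\,,\qquad
(\Delta y)(v)=\sum_{e=vw}\al_e\,(y(v)-y(w))\,,
\]
where the second sum runs over the lines bounding $v$. We call $y$ harmonic if $\Delta y=0$ on the inner faces. Let $h_i$ be the harmonic function with $h_i(j)=\delta_{ij}$ on the outer faces. By the maximum principle $h_i\ge0$ and $\sum_ih_i=1$. For given outer values, $\mathcal E_\al$ is minimized by the harmonic extension, and
\begin{equation}
\min\mathcal E_\al(y)=\sum_{i<j}\La_{ij}\,(y(i)-y(j))^2\,,\qquad \La_{ij}=\La_{ji}=-(\Delta h_j)(i)\ge0\,.
\label{dir}
\end{equation}

The momentum of the line $vw$ can be written as $y(v)-y(w)$, where $y(i+1)-y(i)=p_i$ and the inner values of $y$ are the loop momenta. Hence $U$ is the determinant of $\mathcal E_\al$ on the functions vanishing on the outer faces, and
\begin{equation}
Q=s\,\La_{13}+t\,\La_{24}+\sum_iM_i^2\,\La_{i,i+1}\,.
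\label{Q}
\end{equation}
The lines crossed by a path of faces from $1$ to $3$ form an $s$-cut. A path from $2$ to $4$ gives a $t$-cut, and a path from $i$ to $i+1$ gives an $i$-cut.

For $\la\in\R_+^4$ we define
\begin{equation}
H=\sum_i\la_ih_i\,,\qquad (T_\la\al)_e=\al_e\,H(v)\,H(w)\quad(e=vw)\,.
\label{T}
\end{equation}
Note that $H$ depends on $\al$, so that $T_\la$ is nonlinear. Quantities written without argument are evaluated at $\al$.

\medskip\noindent
{\bf Proposition}:\\
{\it i) The maps $T_\la$ form an action of the multiplicative group $\R_+^4$ on $\R_+^E$, and
\[
U(T_\la\al)=U\prod_{v\ \rm inner}H(v)^2\,,\qquad \La_{ij}(T_\la\al)=\la_i\la_j\,\La_{ij}\,.
\]
ii) They preserve the measure $\prod_ed\al_e/\al_e$.\\[.1cm]
iii) For $\la_3=\la_1$ and $\la_4=\la_2$ we have
\[
S(T_\la\al)=\la_1^2\,A+2\la_1\la_2\,B+\la_2^2\,C
\]
with nonnegative functions $A,B,C$ of $\al$. If (\ref{H}) holds, then
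\begin{equation}
A\ge s_0\,\La_{13}\,,\qquad C\ge t_0\,\La_{24}\,,\qquad \sum_iM_i^2\,\La_{i,i+1}\le(1-\kappa)\,2B\,.
\label{ABC}
\end{equation}}

\noindent
{\it Proof}:\\
i) We multiply the identity
\begin{multline*}
H(v)H(w)\,(y(v)-y(w))^2=\big((Hy)(v)-(Hy)(w)\big)^2\\
-\big(H(v)-H(w)\big)\big((Hy^2)(v)-(Hy^2)(w)\big)
\end{multline*}
by $\al_e$ and sum over the lines. Since $H$ is harmonic, the result is
\[
\mathcal E_{T_\la\al}(y)=\mathcal E_\al(Hy)-\sum_{i=1}^4\la_i\,(\Delta H)(i)\ y(i)^2\,.
\]
The last sum involves only the outer values of $y$. This gives the formula for $U$. It also shows that $y$ is harmonic for $T_\la\al$ if and only if $Hy$ is harmonic for $\al$. Minimizing over the inner values and comparing the coefficients of $y(i)y(j)$, $i\ne j$, in (\ref{dir}), we get the formula for $\La_{ij}$. Moreover $h_i(T_\la\al)=\la_ih_i/H$. The function which defines $T_{\la'}$ at the point $T_\la\al$ is therefore $\sum\la'_i\la_ih_i/H$, so that $T_{\la'}T_\la=T_{\la'\la}$. Clearly $T_{(1,1,1,1)}$ is the identity.\\[.1cm]
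ii) In the coordinates $\log\al_e$, the generator belonging to $\la_i$ is the vector field with components $h_i(v)+h_i(w)$. We show that its divergence vanishes. Let $\Gamma$ be the inverse of $\Delta$ on the inner faces with Dirichlet conditions. It is symmetric, and we extend it by zero to the outer faces. Differentiating $\Delta h_i=0$ with respect to $\al_e$, $e=vw$, gives for every face $x$
\[
\partial_{\al_e}h_i(x)=-\big(\Gamma(x,v)-\Gamma(x,w)\big)\big(h_i(v)-h_i(w)\big)\,.
\]
The divergence is thus
\[
-\sum_{e=vw}\al_e\big(\Gamma(v,v)-\Gamma(w,w)\big)\big(h_i(v)-h_i(w)\big)=-\sum_v\Gamma(v,v)\,(\Delta h_i)(v)=0\,,
\]
because $\Delta h_i$ vanishes on the inner faces and $\Gamma$ on the outer ones.\\[.1cm]
iii) With $h=h_1+h_3$ and $h'=h_2+h_4$ we have $H=\la_1h+\la_2h'$, and hence
\[
A=\sum_{e=vw}m_e^2\al_e\,h(v)h(w)\,,\qquad C=\sum_{e=vw}m_e^2\al_e\,h'(v)h'(w)\,,
\]
\[
2B=\sum_{e=vw}m_e^2\al_e\,\big(h(v)h'(w)+h'(v)h(w)\big)\,.
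\]
Give the line $e$ the length $m_e$, and let $y(v)$ be the minimum of $\sqrt{s_0}$ and the distance from the face $1$ to $v$. Then $y(1)=0$, $y(3)=\sqrt{s_0}$ by (\ref{H}), and $|y(v)-y(w)|\le m_e$. So (\ref{dir}) yields $S\ge\mathcal E_\al(y)\ge s_0\La_{13}$ for every $\al$. We apply this at $T_\la\al$ with $\la_1=1$ and let $\la_2\to0$. By i) we obtain $A\ge s_0\La_{13}$. The bound on $C$ follows in the same way.

For the last inequality let $j=i+1$, and consider the antisymmetric current
\[
J_e(v,w)=\al_e\,\big(h_i(v)h_j(w)-h_j(v)h_i(w)\big)\,.
\]
Its divergence $\sum_{e=vw}J_e(v,w)=(h_j\Delta h_i-h_i\Delta h_j)(v)$ equals $\La_{ij}$ at $v=i$ and $-\La_{ij}$ at $v=j$, and it vanishes elsewhere. Now give $e$ the length $m_e^2$, and let $y(v)$ be the minimum of $M_i^2/(1-\kappa)$ and the distance from $i$ to $v$. Then $y(i)=0$, and $y(j)=M_i^2/(1-\kappa)$ by (\ref{H}). Summation by parts gives
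\begin{align*}
\frac{M_i^2}{1-\kappa}\,\La_{ij}&=\sum_{e=vw}J_e(v,w)\,\big(y(w)-y(v)\big)\\
&\le\sum_{e=vw}m_e^2\al_e\,\big(h_i(v)h_j(w)+h_j(v)h_i(w)\big)\,.
\end{align*}
The four pairs $\{i,i+1\}$ are exactly the pairs of one odd and one even index. The right hand sides therefore add up to $2B$. \qed

\section{Analyticity}

We now prove Theorem 1. From here on $\la_3=\la_1$ and $\la_4=\la_2$. By (\ref{Q}) and the Proposition
\begin{equation}
\Phi(T_\la\al)=\la_1^2\,a+2\la_1\la_2\,b+\la_2^2\,c\,,
\label{quad}
\end{equation}
\[
a=A-s\La_{13}\,,\qquad b=B-\tfrac12\sum_iM_i^2\La_{i,i+1}\,,\qquad c=C-t\La_{24}\,.
\]
Thus $s$ enters only $a$, $t$ enters only $c$, and $\kappa B\le b\le B$. We extend the right hand side of (\ref{quad}) to the open set
\[
\mathcal O=\Big\{(\la_1,\la_2,s,t):\ |\arg\la_j|<\frac\pi4\,,\ \ \re[\la_1^2(s_0-s)]>0\,,\ \ \re[\la_2^2(t_0-t)]>0\Big\}.
\]
By (\ref{ABC}), $a=(A-s_0\La_{13})+(s_0-s)\La_{13}$ is a combination of $1$ and $s_0-s$ with nonnegative coefficients, and similarly for $c$. Using $S=A+2B+C$ we get on $\mathcal O$, for all $\al$,
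\begin{equation}
\re\big(\la_1^2a+2\la_1\la_2b+\la_2^2c\big)\ge\eta\,S\,,
\label{low}
\end{equation}
\[
\eta=\min\Big\{\re\la_1^2\,,\ \frac{\re[\la_1^2(s_0-s)]}{s_0}\,,\ \re\la_2^2\,,\ \frac{\re[\la_2^2(t_0-t)]}{t_0}\,,\ \kappa\,\re(\la_1\la_2)\Big\}>0\,.
\]
For $\la_1=\la_2=1$ this shows that (\ref{I}) converges for $\re s<s_0$, $\re t<t_0$, and that the Lemma applies.

For such $s,t$ and for positive $\la_1,\la_2$ we substitute $\al\to T_\la\al$ in (\ref{I}). By i) and ii)
\begin{equation}
I=\int_{\R_+^E}d\mu(\al)\ W(\al;\la_1,\la_2)\ \exp\big(-\la_1^2a-2\la_1\la_2b-\la_2^2c\big)\,,
\label{main}
\end{equation}
\[
W=\prod_v\big(\la_1h(v)+\la_2h'(v)\big)^{\chi_v}\,.
\]
The product is over all faces. The exponent $\chi_v$ is the sum of the $\nu_e$ over the lines bounding $v$, diminished by $D$ if $v$ is an inner face.

Since $h+h'=1$, each bracket in $W$ lies on the segment joining $\la_1$ and $\la_2$. On $\mathcal O$ the function $W$ is therefore holomorphic in $\la$, and bounded uniformly in $\al$ and locally uniformly in $\la$. By (\ref{pc}) and (\ref{low}) the right hand side of (\ref{main}) is a holomorphic function $\tilde I$ on $\mathcal O$.

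The projection of $\mathcal O$ to the variables $(s,t)$ is the product of the two cut planes. Each fibre is a product of two open sectors, so the fibres are connected, and so is $\mathcal O$. The derivatives $\partial_{\la_j}\tilde I$ vanish for positive $\la_1,\la_2$ and $\re s<s_0$, $\re t<t_0$. Hence they vanish on all of $\mathcal O$. Consequently $\tilde I$ depends only on $(s,t)$, and it continues $I$ holomorphically to the product of the cut planes.

To bound it, we choose $|\la_1|=|\la_2|=1$ and
\[
\arg\la_1=-\tfrac14\arg(s_0-s)\,,\qquad \arg\la_2=-\tfrac14\arg(t_0-t)\,.
\]
Then $\la_1^2$ and $\la_1^2(s_0-s)$ have the arguments $\mp\frac12\arg(s_0-s)$, whose cosine is at least $d_s/(2|s_0-s|)$. The same holds for $\la_2$ and $t$, and $\re(\la_1\la_2)\ge\min_j\re\la_j^2$. It follows that
\begin{equation}
\eta\ge\frac\kappa2\,\min\Big\{\frac{d_s}{s_0+|s|}\,,\ \frac{d_t}{t_0+|t|}\Big\}\,.
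\label{eta}
\end{equation}
The brackets in $W$ have modulus between $2^{-1/2}$ and $1$. So (\ref{pc}) gives $|I|\le K\eta^{-\re\om}$, which implies (\ref{temp}). This proves Theorem 1. \qed

The last condition in (\ref{H}) was used only to keep $b$ positive. It cannot be relaxed: for $2m^2<M^2<4m^2$ the triangle graph with lines of mass $m$ has an anomalous threshold at $s=4M^2-M^4/m^2<4m^2$ [KSW]. The two-loop graph of [ELPT] also violates this condition at the masses where its complex singularities appear.

\section{The double spectral function}

We turn to Theorem 2. Each of $\La_{13}$, $\La_{24}$ is either everywhere positive or identically zero. In the latter case $I$ does not depend on one of the variables and $\rho=0$. So we may assume that both are positive. We put $\La_*=\sum_i\La_{i,i+1}$ and start from two inequalities.

The first one is
\begin{equation}
S\ \ge\ S_0:=s_0\,\La_{13}+t_0\,\La_{24}+(r^2+r'^2)\,\La_*\,.
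\label{S0}
\end{equation}
Let $d$ be the distance between faces for the lengths $m_e$, and set $r_1=r_3=r$, $r_2=r_4=r'$. By hypothesis $d(i,j)\ge r_i+r_j$ for $i\ne j$. The functions $u_i=\max(0,\,r_i-d(i,\cdot))$ thus have disjoint supports. The $\R^2$-valued function $y=(u_1-u_3,\,u_2-u_4)$ satisfies $|y(v)-y(w)|\le m_e$ for $e=vw$. This is clear if at most one $u_i$ is nonzero on $\{v,w\}$. If $u_i(v)>0$ and $u_j(w)>0$ with $i\neq j$, then
\[
|y(v)-y(w)|\le u_i(v)+u_j(w)\le d(i,j)-d(i,v)-d(j,w)\le m_e\,.
\]
The outer values of $y$ are $(\pm r,0)$ and $(0,\pm r')$. Applying (\ref{dir}) to both components gives (\ref{S0}).

The second inequality comes from the sign of the circular minors of a planar network [CIM]. For four boundary nodes in cyclic order this says $\La_{12}\La_{34}\ge\La_{13}\La_{24}$ and $\La_{23}\La_{41}\ge\La_{13}\La_{24}$. Hence
\begin{equation}
\La_*\ge4\sqrt{\La_{13}\La_{24}}\,.
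\label{cim}
\end{equation}

Now fix $s_*=s_0+\sigma$ and $t_*=t_0+\tau$ with $\sigma,\tau>0$ and $\sigma\tau<4\zeta^2$. It suffices to show that $\rho=0$ on $(0,s_*)\times(0,t_*)$. Consider the slice
\[
\Sigma=\{\al:\ \La_{13}=\tau\,,\ \La_{24}=\sigma\}\,.
\]
On $\Sigma$ and at $(s_*,t_*)$ we have by (\ref{cim})
\[
S_0-Q=\zeta\La_*-2\sigma\tau\ge\big(\zeta-\tfrac12\sqrt{\sigma\tau}\big)\La_*\ge q\,S_0
\]
for some $0<q<1$, since $S_0$ is bounded by a multiple of $\La_*$ there. With (\ref{S0}) we conclude that $P=a+2b+c=S-Q$ satisfies $\re P\ge qS$ on $\Sigma$ whenever $\re s\le s_*$, $\re t\le t_*$. Also $\La_{13}\le S/s_0$ and $\La_{24}\le S/t_0$. So there is $\varepsilon>0$ such that on $\Sigma$
\begin{equation}
|P|\ge qS\,,\qquad|\arg P|\le\pi/8\,,\qquad|a|+|c|\le KS
\label{P}
\end{equation}
for $s\in X=\{0<\re s<s_*,\ |\im s|<\varepsilon\}$ and $t\in Y=\{0<\re t<t_*,\ |\im t|<\varepsilon\}$.

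By i) of the Proposition, $(\al,\la_1,\la_2)\mapsto T_\la\al$ is a diffeomorphism from $\Sigma\times\R_+^2$ onto $\R_+^E$. By ii), $\prod d\al_e/\al_e$ becomes the product of a measure on $\Sigma$ with $d\la_1d\la_2/(\la_1\la_2)$. We put $\la_1=\xi\la_2$ and integrate over $\la_2$, using $\sum_v\chi_v=2\om$. For $\re s<s_0$, $\re t<t_0$ this gives
\begin{equation}
I=\int_\Sigma d\tilde\mu(\al)\int_0^\infty\frac{d\xi}\xi\ W(\al;\xi,1)\ (a\xi^2+2b\xi+c)^{-\om}
\label{orb}
\end{equation}
with a complex measure $\tilde\mu$ independent of $s,t$. By (\ref{pc}) this integral converges absolutely when $a,b,c$ are replaced by $A,B,C$. We split it at $\xi=1$ as $I=I_>+I_<$.

In $I_>$ we set $\xi=1+zx$ with $0<x<\infty$, at first for $z>0$. Then
\begin{equation}
a\xi^2+2b\xi+c=P+2(a+b)\,zx+a\,z^2x^2\,.
\label{three}
\end{equation}
Let $s\in X$ with $\im s>0$, let $t\in Y$, and take $z=e^{i\pi/4}$. Since $\im a<0$ and $b\ge0$, we have $-\pi<\arg a\le\arg(a+b)<0$. The three terms in (\ref{three}) thus have arguments in $[-\frac\pi8,\frac\pi8]$, $(-\frac{3\pi}4,\frac\pi4)$ and $(-\frac\pi2,\frac\pi2)$, and the last two arguments differ by at most $\frac{3\pi}4$. All three terms lie in a sector of opening $\frac{7\pi}8$ which avoids the negative axis. Their sum lies in the same sector, and its modulus is at least
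\[
\cos\tfrac{7\pi}{16}\ \big(|P|+2|a+b|\,x+|a|\,x^2\big)\,.
\]
As in section 4 we have $|a|\ge A\,\im s/(2(s_0+|s|))$. Moreover $\kappa Bx\le|a+b|\,x+\frac12|a|(1+x^2)$. Together with (\ref{P}) this bounds the modulus of (\ref{three}) from below by
\[
K^{-1}\,\im s\ \big(A(1+x)^2+2B(1+x)+C\big)\,.
\]
Furthermore $|W(\al;1+zx,1)|\le K|W(\al;1+x,1)|$ and $|1+zx|\ge(1+x)/2$. So the integral along the rotated ray is holomorphic for $s\in X$, $\im s>0$ and {\it all} $t\in Y$, and it is bounded by $K(\im s)^{-\re\om}$.

This function continues $I_>$. Indeed, near a real point with $s<s_0$, $t<t_0$ the arguments of $P$, $a$ and $a+b$ are uniformly small. The integral is then holomorphic in $z$ near the sector $|\arg z|\le\pi/4$ and independent of $z>0$, hence independent of $z$.

For $\im s<0$ we use $z=e^{-i\pi/4}$. Exchanging the roles of $\la_1,s$ and $\la_2,t$, we see likewise that $I_<$ continues to all $s\in X$ and to $t\in Y$ with $\im t\ne0$. By the identity theorem $I=I_>+I_<$ on each of the four components of $(X\setminus\R)\times(Y\setminus\R)$. The first term has no discontinuity in $t$, and the second has none in $s$. So $\rho=0$ on $(0,s_*)\times(0,t_*)$, and Theorem 2 is proven. \qed

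For equal masses we may always take $r=r'=m$. Then every planar 1PI graph has its double spectral function in the region
\[
(s-4m^2)(t-4m^2)\ge4m^4\,,
\]
which is that of the box [Man2].

In $\vp^4$-theory more is true. For a set $\mathcal V$ of vertices let $|\partial\mathcal V|$ be the number of internal lines leaving it. This number has the parity of the number of legs attached to $\mathcal V$. So $i$-cuts have at least three lines, and the smallest $s$- and $t$-cuts have an even number of lines. If $\mathcal V$ carries exactly the legs $1,2$ and $\mathcal V'$ exactly the legs $2,3$, then
\[
|\partial\mathcal V|+|\partial\mathcal V'|\ge|\partial(\mathcal V\cap\mathcal V')|+|\partial(\mathcal V\cup\mathcal V')|\ge6\,.
\]
Hence Theorem 2 applies with $(r,r')=(m,2m)$ or $(2m,m)$. {\it To all orders, the planar double spectral function of $\vp^4_4$-theory vanishes outside the two regions}
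\[
(s-4m^2)(t-16m^2)\ge64m^4\,,\qquad(s-16m^2)(t-4m^2)\ge64m^4\qquad(s,t>4m^2)\,.
\]
Their boundaries are the leading curves of elastic unitarity. This is the support expected in [CSZ2].

For convergent integrals the positivity of all $m_e$ was used only through (\ref{pc}). Theorems 1 and 2 therefore remain true for an integral with some massless lines, provided their hypotheses hold and (\ref{pc}) is finite. This covers the convergent scalar integrals with a massive perimeter which occur in [CH], [AAHZ].

\section{The first nonplanar graph}

In $\vp^4$-theory the connected on-shell four-point function reduces to the 1PI one once the external self-energies are removed. A 1PI graph with at most three loops has at most four vertices. Joining its legs at one more vertex, we get a four-valent graph with at most five vertices. By Kuratowski's theorem this graph is planar unless it is the complete graph on five vertices. So $G$ is either planar for one of the three inequivalent cyclic orders of the legs, in which case Theorem 1 applies, or it is the tetrahedron with one leg at each vertex. The latter has no divergent subgraph and is renormalized by subtracting a constant. To prove Theorem 3 it remains to treat its integral (\ref{I}), with all masses equal to $m$.

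Put $w_{ij}=1/\al_{ij}$ for the line joining the vertices $i$ and $j$. Up to a null set, $\R_+^6$ is the union of three regions, according to which of $w_{12}w_{34}$, $w_{23}w_{41}$, $w_{13}w_{24}$ is the smallest. They are exchanged by permutations of the legs. We show that the region $\mathcal R$ in which $w_{13}w_{24}$ is the smallest contributes a function of Mandelstam type in $(s,t)$.

The form $Q$ is obtained by inserting the $p_i$ into the quadratic form $R$ on $\{J\in\R^4:\sum J_i=0\}$ which is inverse to $\sum_{i<j}w_{ij}(x_i-x_j)^2$. We can write uniquely
\[
R(J)=f\,(J_1+J_2)^2+g\,(J_2+J_3)^2+\sum_i\ell_iJ_i^2\,,\quad\text{so that}\quad Q=sf+tg+m^2\sum_i\ell_i\,.
\]
For $J_i=y_{i+1}-y_i$, the form $R$ is again the energy of a network on four nodes. By the matrix tree theorem its determinant is $V=V_++V_0+V_-$, where
\[
V_+=f(\ell_1+\ell_2)(\ell_3+\ell_4)\,,\qquad V_-=g(\ell_2+\ell_3)(\ell_4+\ell_1)\,,
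\]
\[
V_0=(\ell_1+\ell_2)P_{12}+(\ell_3+\ell_4)P_{34}\,,\qquad P_{i,i+1}=\ell_{i+2}\ell_{i+3}+fg\,.
\]
Inverting $R$ gives $w_{ij}=N_{ij}/V$ with
\[
N_{13}=\ell_2\ell_4-fg\,,\qquad N_{24}=\ell_1\ell_3-fg\,,\qquad N_{12}=P_{12}+f(\ell_3+\ell_4)\,.
\]
The other $N_{i,i+1}$ follow by the cyclic shift $i\to i+1$, which exchanges $f$ and $g$. Conversely
\[
f=V(w_{12}w_{34}-w_{13}w_{24})\,,\qquad g=V(w_{23}w_{41}-w_{13}w_{24})\,.
\]
Also $\ell_1>0$, because it is the Green function of the network $w$ between the vertices $2$ and $4$ with the vertex $1$ grounded, and likewise for the other $\ell_i$. Thus $(f,g,\ell)$ are coordinates on $\mathcal R$, with range
\[
f,\,g,\,\ell_i>0\,,\qquad N_{13}>0\,,\quad N_{24}>0\,.
\]
The inversion of symmetric $3\times3$ matrices has Jacobian $V^{-4}$, and $U=V^{-1}\prod\al_{ij}$. Hence $d\mu$ is $df\,dg\,d\ell$ times a constant and a product of powers of $V$ and the $N_{ij}$.

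The role of $T_\la$ is now played by
\[
(f,g,\ell_i)\mapsto(\la_1^2f,\ \la_2^2g,\ \la_1\la_2\ell_i)\,,
\]
which maps $\mathcal R$ onto itself. The transformed parameters $\al_{ij}=V/N_{ij}$ are
\begin{align}
\al_{13}(\la)&=\big(\la_1^2V_++\la_1\la_2V_0+\la_2^2V_-\big)/N_{13}\,,\nonumber\\
\al_{12}(\la)&=\la_1\la_2(\ell_1+\ell_2)+\la_2^2\,\frac{V_-}{P_{12}}+Z_{12}(\la)\,,\label{a12}\\
Z_{12}(\la)&=\frac{N_{13}N_{24}}{fP_{12}}\,\Big(\frac1{\la_2^2}+\frac{P_{12}}{f(\ell_3+\ell_4)}\,\frac1{\la_1\la_2}\Big)^{-1}.\nonumber
\end{align}
Formula (\ref{a12}) is checked by multiplying with $\la_2P_{12}+\la_1f(\ell_3+\ell_4)$ and using
\[
P_{12}P_{34}=fV_-+N_{13}N_{24}\,.
\]
The other four parameters follow by the cyclic shift, which also exchanges $\la_1$ and $\la_2$. Adding them up we find
\[
S(\la)=\la_1^2A+2\la_1\la_2B+\la_2^2C+m^2\sum_iZ_{i,i+1}(\la)\,,
\]
with $2B\ge2m^2\sum\ell_i$ and
\[
A=m^2\,V_+\Big(\frac1{N_{13}}+\frac1{N_{24}}+\frac1{P_{23}}+\frac1{P_{41}}\Big)\,.
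\]
The four denominators are positive and their sum is $V_+/f$. So $A\ge16m^2f$, and in the same way $C\ge16m^2g$. These are the inequalities (\ref{ABC}) with $s_0=t_0=16m^2$ and $\kappa=1/2$.

Two things differ from section 4. The first is the presence of the terms $Z_{i,i+1}$. On $\mathcal O$ the argument of $Z_{12}(\la)$ lies between those of $\la_2^2$ and $\la_1\la_2$, and $|Z_{12}(\la)|\ge Z_{12}(1,1)\min_j|\la_j|^2$. The same holds for the other $Z_{i,i+1}$, with $\la_1$ and $\la_2$ exchanged where appropriate. So (\ref{low}) remains valid with a locally uniform positive constant, which for $|\la_1|=|\la_2|=1$ can be taken to be the same $\eta$.

The second is the weight $W$. It is now a product of powers of $\la_1,\la_2$ and of convex combinations of $\la_1,\la_2$ or of $\la_1^2,\la_1\la_2,\la_2^2$. On $\mathcal O$ these combinations have positive real part, locally uniformly in $\la$ and uniformly on $\mathcal R$. For $|\la_1|=|\la_2|=1$ their moduli lie between $\eta$ and $1$, so that $|W|\le K\eta^{-k}$ for some $k$.

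The rest of section 4 applies without change, and the contribution of $\mathcal R$ is of Mandelstam type with thresholds $16m^2$. The other two regions give functions of the same type in $(t,u)$ and $(u,s)$. The estimate (\ref{low}) in the three regions shows that the Lemma applies near $s=t=u=4m^2/3$. A polynomial in $s,t$ is a polynomial in any two of $s,t,u$, so (\ref{red}) extends the decomposition to the renormalized integral. This proves Theorem 3. \qed

In summary: {\it for the scattering of the lightest particle, the planar four-point function satisfies the Mandelstam representation in every order of perturbation theory, and in massive $\vp^4_4$-theory the full four-point function satisfies it up to three loops.}

\bigskip\noindent
{\bf References}:

\begin{description}
\item[{[AAHZ]}] L.F. Alday, E. Armanini, K. H\"aring and A. Zhiboedov, From partons to strings: scattering on the Coulomb branch of $\mathcal N=4$ SYM, arXiv:2510.19909.
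\item[{[BEG]}] J. Bros, H. Epstein and V. Glaser, A proof of the crossing property for two-particle amplitudes in general quantum field theory, Commun. Math. Phys. {\bf 1}, 240 (1965).
\item[{[BM]}] P. Breitenlohner and D. Maison, Dimensional renormalization and the action principle, Commun. Math. Phys. {\bf 52}, 11 (1977).
\item[{[CH]}] S. Caron-Huot and J.M. Henn, Iterative structure of finite loop integrals, JHEP {\bf 06}, 114 (2014).
\item[{[CIM]}] E.B. Curtis, D. Ingerman and J.A. Morrow, Circular planar graphs and resistor networks, Linear Algebra Appl. {\bf 283}, 115 (1998).
\item[{[CSZ1]}] M. Correia, A. Sever and A. Zhiboedov, An analytical toolkit for the S-matrix bootstrap, arXiv:2006.08221.
\item[{[CSZ2]}] M. Correia, A. Sever and A. Zhiboedov, Probing multi-particle unitarity with the Landau equations, arXiv:2111.12100.
\item[{[DHSS]}] J.M. Drummond, J. Henn, V.A. Smirnov and E. Sokatchev, Magic identities for conformal four-point integrals, JHEP {\bf 01}, 064 (2007).
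\item[{[Doo]}] J.L. Doob, Conditional Brownian motion and the boundary limits of harmonic functions, Bull. Soc. Math. France {\bf 85}, 431 (1957).
\item[{[Ed]}] R.J. Eden, Proof of the Mandelstam representation for every order in perturbation theory, Phys. Rev. {\bf 121}, 1567 (1961).
\item[{[ELOP]}] R.J. Eden, P.V. Landshoff, D.I. Olive and J.C. Polkinghorne, The Analytic S-Matrix, Cambridge University Press (1966).
\item[{[ELPT]}] R.J. Eden, P.V. Landshoff, J.C. Polkinghorne and J.C. Taylor, Acnodes and cusps on Landau curves, J. Math. Phys. {\bf 2}, 656 (1961).
\item[{[Kop]}] Ch. Kopper, Continuity of the four-point function of massive $\vp_4^4$-theory above threshold, Rev. Math. Phys. {\bf 19}, 725 (2007).
\item[{[KSW]}] R. Karplus, C.M. Sommerfield and E.H. Wichmann, Spectral representations in perturbation theory I, Phys. Rev. {\bf 111}, 1187 (1958).
\item[{[LPT]}] P.V. Landshoff, J.C. Polkinghorne and J.C. Taylor, A proof of the Mandelstam representation in perturbation theory, Nuovo Cimento {\bf 19}, 939 (1961).
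\item[{[Man1]}] S. Mandelstam, Determination of the pion-nucleon scattering amplitude from dispersion relations and unitarity. General theory, Phys. Rev. {\bf 112}, 1344 (1958).
\item[{[Man2]}] S. Mandelstam, Analytic properties of transition amplitudes in perturbation theory, Phys. Rev. {\bf 115}, 1741 (1959).
\item[{[Mar]}] A. Martin, Extension of the axiomatic analyticity domain of scattering amplitudes by unitarity I, Nuovo Cimento {\bf A42}, 930 (1966).
\item[{[Miz]}] S. Mizera, Crossing symmetry in the planar limit, arXiv:2104.12776.
\item[{[Nak]}] N. Nakanishi, Graph Theory and Feynman Integrals, Gordon and Breach (1971).
\item[{[Pan]}] E. Panzer, On hyperlogarithms and Feynman integrals with divergences and many scales, JHEP {\bf 03}, 071 (2014).
\item[{[PSV]}] M.F. Paulos, M. Spradlin and A. Volovich, Mellin amplitudes for dual conformal integrals, JHEP {\bf 08}, 072 (2012).
\item[{[Spe]}] E. Speer, Generalized Feynman Amplitudes, Princeton University Press (1969).
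\item[{[Tar]}] O.V. Tarasov, Connection between Feynman integrals having different values of the space-time dimension, Phys. Rev. {\bf D54}, 6479 (1996).
\item[{[tH]}] G. 't Hooft, A planar diagram theory for strong interactions, Nucl. Phys. {\bf B72}, 461 (1974).
\item[{[Tod]}] I.T. Todorov, Analytic Properties of Feynman Diagrams in Quantum Field Theory, Pergamon Press (1971).
\item[{[Vla]}] V.S. Vladimirov, Methods of the Theory of Functions of Many Complex Variables, MIT Press (1966).
\item[{[Wan]}] G. Wanders, On the analytic properties of the 4-point function in perturbation theory, Nuovo Cimento {\bf 17}, 535 (1960).
\end{description}

\end{document}
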